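\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Ste}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ot}{\otimes}
\newcommand{\fil}[1]{\langle #1\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\Def}{\textbf}
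\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\TQ}{TQ}
\DeclareMathOperator{\triv}{triv}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[The integration of spectral Lie algebras]{The integration of spectral Lie algebras and the realizability of Whitehead products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quillen showed that every connected differential graded Lie algebra over $\Q$ comes from a space. We prove a version of this theorem over the $p$-local sphere spectrum, with no restriction on the range of degrees. Every simply connected $p$-local spectral Lie algebra functorially determines a space with the same homotopy groups, whose Whitehead product is $p$ times the Lie bracket. The factor $p$ is optimal. We then specialize to graded Lie rings. A torsion-free graded Lie ring is the homotopy Lie ring of a space if, for each prime $p$, its reduction mod $p$ is nilpotent of class at most $\max(1,p-2)$. We give non-realizable examples of class $p+1$.
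\end{abstract}

\maketitle

\section{Realization problem for Whitehead products}

A \Def{$\Pi$-algebra} is a graded group equipped with all the primary operations found on homotopy groups. It is \Def{realizable} if it is isomorphic to $\pi_*X$ for some pointed space $X$. In the simply connected case, Hilton's theorem shows that the operations are generated by Whitehead products and by the compositions $\alpha^*\colon\pi_nX\to\pi_mX$ with classes $\alpha\in\pi_mS^n$ \cite[Chapter XI]{Whitehead}. The Whitehead products by themselves form the following structure.

\begin{definition}
A \Def{graded Lie ring} is a graded abelian group $L=\bigoplus_{w\ge1}L_w$ with a bracket which is graded antisymmetric and satisfies the graded Jacobi identity. We also require $[x,x]=0$ for $x$ of even degree and $[x,[x,x]]=0$ for $x$ of odd degree.

The \Def{homotopy Lie ring} of a simply connected space $X$ is $\pi_*\Omega X$ with the Samelson product. Up to signs, this is $\pi_{*+1}X$ with the Whitehead product. It satisfies antisymmetry and the Jacobi identity, though not always the last two requirements.
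\end{definition}

Lie rings have a counterpart in stable homotopy theory. A \Def{spectral Lie algebra} is an algebra $\fg$ over the operad formed by the Goodwillie derivatives of the identity \cite{Salvatore} \cite{Ching}. Its homotopy groups carry an action of the stable stems and a bracket $\pi_a\fg\times\pi_b\fg\to\pi_{a+b-1}\fg$. We call $\fg$ \Def{simply connected} if $\pi_i\fg=0$ for $i\le1$. The groups $\pi_*\fg$ thus look much like the homotopy groups of a space, and one can ask whether $\fg$ can be integrated to a space.

\begin{definition}\label{Integration}
Let $\lambda\in\Z_{(p)}$. An \Def{integration functor with constant $\lambda$} is a functor $\Exp$ from simply connected $p$-local spectral Lie algebras to simply connected pointed spaces, with a natural equivalence of pointed spaces
\[
\Omega\Exp(\fg)\simeq\Omega^{\infty+1}\fg .
\]
We require that, under the resulting isomorphism $\pi_*\Exp(\fg)\cong\pi_*\fg$, the Whitehead product of $x$ and $y$ be $\pm\lambda[x,y]$, with a sign depending only on the degrees.
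\end{definition}

The functor $\Omega^\infty$ has constant $0$: it realizes the stable operations and discards the bracket. The problem is to keep as much of the bracket as possible.

\subsection*{Background on the problem}

\begin{example}
Over $\Q$, all of the bracket can be kept. By Quillen's theorem \cite{Quillen}, every rational graded Lie ring is a homotopy Lie ring. The space can be constructed as a space of Maurer--Cartan elements \cite{Hinich} \cite{Getzler}, whose Samelson products are described in \cite{Berglund}. This construction is corepresented by a universal Maurer--Cartan Lie algebra \cite{BFMT} \cite{RNV}, a point of view which we borrow.
\end{example}

\begin{example}
Dwyer's tame homotopy theory \cite{Dwyer} and Anick's models \cite{Anick} extend Quillen's theory to subrings of $\Q$. At a fixed prime $p$, they apply only in a bounded range of degrees above the connectivity.
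\end{example}

\begin{example}
Heuts \cite{Heuts} identified $v_n$-periodic spaces with $T(n)$-local spectral Lie algebras. That theorem depends on the vanishing of Tate constructions in $T(n)$-local spectra, which fails for $p$-local spectra.

In characteristic $p$, there is an integration theory due to Roca i Lucio \cite{Roca} for the partition Lie algebras of \cite{BM}. These come with divided power operations, which Lie rings and spectral Lie algebras do not have.
\end{example}

\begin{example}
Baues and Frankland \cite{BF} solved the realization problem for $\Pi$-algebras concentrated in two degrees, and found infinitely many non-realizable ones. For an arbitrary number of degrees there are obstruction theories \cite{Blanc} \cite{BDG}. They involve an infinite sequence of obstructions, each depending on earlier choices.
\end{example}

\begin{example}
In group theory, Lazard \cite{Lazard} showed that a Lie algebra which is finite and free over $\Z_p$ integrates to a $p$-adic analytic group once its bracket has been multiplied by $p$ (by $4$ if $p=2$). The reason is that the denominators in the Baker--Campbell--Hausdorff series grow slowly. Our results are homotopical analogues of this theorem.
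\end{example}

\subsection*{Main results and organization}

The main result is Theorem \ref{Main}:
\begin{quote}
\emph{An integration functor with constant $\lambda\in\Z_{(p)}$ exists if and only if $p$ divides $\lambda$.}
\end{quote}
Thus a single factor of $p$ removes every obstruction to integration, in all degrees at once.

Section \ref{sec:Lie} collects facts about spectral Lie algebras. In Section \ref{sec:MC}, we build a Maurer--Cartan Lie algebra over the $p$-local sphere (Theorem \ref{MCExists}). The construction meets one obstruction in each arity. We deduce from computations of Arone and Mahowald \cite{AM} that all the obstruction groups vanish, except for one copy of $\Z/p$ in arity $p$ when $p$ is odd. Section \ref{sec:Int} uses this Lie algebra to construct the integration functor.

Section \ref{sec:Discrete} treats graded Lie rings. Every graded Lie ring over $\Z_{(p)}$ becomes realizable when its bracket is multiplied by $p$ (Theorem \ref{Scaled}). A torsion-free graded Lie ring is realizable as it stands if each reduction mod $p$ is nilpotent of class at most $\max(1,p-2)$ (Theorem \ref{Class}). This includes all rational graded Lie rings. In both theorems we determine the whole $\Pi$-algebra of the realization.

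Section \ref{sec:Non} gives non-realizable Lie rings of class $p+1$, which show that the constant $p$ is optimal. For odd $p$, we do not know whether the bound $p-2$ can be raised to $p-1$ or $p$. Three technical proofs are deferred to Section \ref{sec:Proofs}.

\subsection*{Notations and conventions}

We work with $\infty$-categories and write $\ot$ for the smash product of spectra.

A \Def{base} is a connective $\Z$-graded $E_\infty$-ring $R=(R_m)_{m\in\Z}$. We call this grading the \Def{twist}; it introduces no signs. Let $\CC$ be the category of graded $R$-modules, and let $u\in\CC$ be free on a generator of twist $-1$. For $M\in\CC$, we write $\abs M=M_{-1}$ for the spectrum of maps $u\to M$. Thus $\abs{u^{\ot k}}=R_{k-1}$.

The main example is $R=\Sph_{(p)}[t^{\pm1}]$, with $t$ of twist $1$. Then $\CC$ is the category of $p$-local spectra, $u$ is the sphere, and $\abs M=M$. Graded subrings of $\Q[t]$ will serve as bases in Section \ref{sec:Discrete}.

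\section{Spectral Lie algebras}\label{sec:Lie}

\subsection*{Free algebras and Quillen homology}

We refer to \cite{Ching} and \cite{HeutsSurvey} for the following facts. The $k$-th term $\partial_k$ of the spectral Lie operad is a finite wedge of spheres $S^{1-k}$. We have $\partial_1=S^0$, and $\partial_2=S^{-1}$ with trivial $\Sigma_2$-action. In any presentably symmetric monoidal stable category, the operad defines a monad
\[
\LL(M)=\bigoplus_{k\ge1}D_k(M),\qquad D_k(M)=(\partial_k\ot M^{\ot k})_{h\Sigma_k}.
\]
We call its algebras Lie algebras. Their limits are computed on underlying objects. The trivial algebra functor $\triv$ has a left adjoint $\TQ$, called Quillen homology, and $\TQ(\fa)$ is the realization of the bar construction $[n]\mapsto\LL^n(\fa)$. These constructions, and colimits of Lie algebras, commute with colimit-preserving symmetric monoidal functors.

Since $\Sigma_k$ acts trivially on $u^{\ot k}$, we have
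\[
\abs{D_k(\Sigma^nu)}\simeq D_k(S^n)\ot R_{k-1}.
\]
If $\fg\in\Lie(\CC)$, then $x\in\pi_a\abs\fg$ and $y\in\pi_b\abs\fg$ have a bracket $[x,y]$ of twist $-2$. Hence $c[x,y]\in\pi_{a+b-1}\abs\fg$ is defined for every $c\in\pi_0R_1$.

The next proposition is the computational input of the paper.

\begin{proposition}\label{Layers}
The spectra $D_k(S^n)$ are bounded below and of finite type, and have the following properties.
\begin{enumerate}
\item For $k\ge2$, the spectrum $D_k(S^1)$ is $1$-connective.
\item For every $k$, the spectrum $D_k(S^0)_{(2)}$ is $(-1)$-connective.
\item Let $p$ be odd and $k\ge3$. Then $D_k(S^0)_{(p)}=0$ unless $k=p^j$ or $k=2p^j$ with $j\ge1$. In these cases put $b=-2j$ or $b=-2j-1$, respectively. There is a map
\[
D_k(S^0)_{(p)}\to\Sigma^bH\F_p
\]
whose fiber is connective.
\end{enumerate}
\end{proposition}

\begin{proof}
See Section \ref{sec:Proofs}.
\end{proof}

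\begin{corollary}\label{Groups}
Let $k\ge3$.
\begin{enumerate}
\item The group $\pi_{-2}D_k(S^0)_{(p)}$ vanishes unless $k=p$. For $k=p$, it is $\Z/p$ and injects into $H_{-2}(D_p(S^0);\F_p)$.
\item If $p$ is odd, then $\pi_{-1}D_k(S^0)_{(p)}=0$.
\item Suppose $H_{-2}(D_k(S^0);\Z)\ne0$. Then this group is killed by an odd prime $p$, and either $k=p$ or $k\in\{p^j,2p^j\}$ with $j\ge3$.
\end{enumerate}
\end{corollary}

\begin{proof}
The map in \ref{Layers}(3) is an isomorphism on homotopy and homology in negative degrees. The groups $H_i(H\F_p;\Z)$ are killed by $p$, and they vanish for $0<i<2p-2$, in particular for $i=1,2,3$.
\end{proof}

\subsection*{Filtered Lie algebras}

Let $\GG$ be the category of sequences $(X_1,X_2,\ldots)$ in $\CC$. We call the index the \Def{weight}, and write $M(i)$ for $M$ placed in weight $i$.

Let $\FF$ be the category of filtered objects $F^0X\leftarrow F^1X\leftarrow\cdots$ in $\CC$ with $\gr^0X=0$ which are complete, meaning $\lim F^iX=0$. Colimits and tensor products in $\FF$ are completed. The functor $\gr\colon\FF\to\GG$ is conservative and preserves limits, colimits, and tensor products.

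We write $M\fil i$ for the filtered object with $F^j=M$ for $j\le i$ and $F^j=0$ for $j>i$. Thus $\Map(M\fil i,X)=\Map(M,F^iX)$. The functor $\GG\to\FF$ sending $X$ to $\prod_iX_i\fil i$ preserves colimits and tensor products. Objects, Lie algebras, and maps in its image are called \Def{split}.

We will use an elementary Hurewicz theorem, with weight in place of connectivity; compare \cite{HH}.

\begin{lemma}\label{Hurewicz}
Let $f\colon\fa\to\fb$ be a map in $\Lie(\GG)$ which is an equivalence in weights less than $k$. Then so is $\TQ(f)$, and the natural map from the cofiber of $\fa_k\to\fb_k$ to the cofiber of $\TQ(\fa)_k\to\TQ(\fb)_k$ is an equivalence.
\end{lemma}

\begin{proof}
The degeneracies map the constant simplicial object $\fa$ to the bar construction. In simplicial degree $n$, the cofiber of $\fa\to\LL^n(\fa)$ consists of the terms of arity at least $2$. In weights at most $k$, these involve only $\fa_1,\ldots,\fa_{k-1}$. So $f$ induces an equivalence in weights at most $k$ between the cofibers of $\fa\to\TQ(\fa)$ and $\fb\to\TQ(\fb)$. Both claims follow.
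\end{proof}

Applying the lemma to $\LL(M(1))\to\triv(M(1))$ gives a splitting, natural in $M\in\CC$,
\begin{equation}\label{Quadratic}
\TQ(\triv M\fil1)/F^3\simeq M\fil1\oplus\Sigma D_2(M)\fil2 .
\end{equation}
Here $\Sigma D_2(M)=(M\ot M)_{h\Sigma_2}$.

\section{Maurer--Cartan algebras}\label{sec:MC}

Over $\Q$, the complete free Lie algebra on a generator $x$ with $dx=\mu[x,x]$ has one-dimensional Quillen homology. We take this property as a definition.

\begin{definition}
A \Def{Maurer--Cartan algebra} over $R$ is an object $\ell\in\Lie(\FF)$ with an equivalence $\TQ(\ell)\simeq u\fil1$.

The equivalence is adjoint to a map $\ell\to\triv u\fil1$. Applying $\TQ$ and using \eqref{Quadratic}, we obtain a map
\[
(1,\mu)\colon u\fil1\to u\fil1\oplus\Sigma D_2(u)\fil2 .
\]
The element $\mu\in\pi_0\abs{\Sigma D_2(u)}=\pi_0R_1$ is the \Def{parameter} of $\ell$.
\end{definition}

For a Maurer--Cartan algebra we have $\gr^1\ell=u$. The resulting map
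\begin{equation}\label{GrFree}
\LL(u(1))\to\gr\ell
\end{equation}
is an equivalence on $\TQ$, hence an equivalence, by Lemma \ref{Hurewicz} and induction on the weight. We will build $\ell$ one weight at a time, as one builds a minimal model.

\begin{definition}
A \Def{$k$-stage} is an object $\ell_k\in\Lie(\FF)$ with $F^{k+1}\ell_k=0$, together with an identification $\gr^1\ell_k\simeq u$, such that $\LL(u(1))\to\gr\ell_k$ is an equivalence in weights at most $k$.
\end{definition}

Let $\ell_k$ be a $k$-stage, and put $T=\TQ(\ell_k)/F^{k+2}$. By Lemma \ref{Hurewicz}, the associated graded of $T$ is $u$ in weight $1$, is $\Sigma D_{k+1}(u)$ in weight $k+1$, and is zero otherwise. So there is a cofiber sequence
\[
\Sigma D_{k+1}(u)\fil{k+1}\to T\to u\fil1\to\Sigma^2D_{k+1}(u)\fil{k+1}.
\]
We call its last map the \Def{obstruction}
\[
o(\ell_k)\in\pi_{-2}\bigl(D_{k+1}(S^0)\ot R_k\bigr).
\]
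Base change along a map $R\to R'$ takes stages to stages and obstructions to obstructions. A split stage has zero obstruction.

\begin{proposition}\label{Extend}
Suppose $o(\ell_k)=0$, and choose a retraction $\rho\colon T\to\Sigma D_{k+1}(u)\fil{k+1}$. Then the fiber $\ell_{k+1}$ of the adjoint map
\[
\ell_k\to K:=\triv\Sigma D_{k+1}(u)\fil{k+1}
\]
is a $(k+1)$-stage.
\end{proposition}

\begin{proof}
Clearly $F^{k+2}\ell_{k+1}=0$. Consider the cartesian square formed by the maps $\gr\ell_{k+1}\to\gr\ell_k$ and $0\to\gr K$. Both are equivalences in weights at most $k$, and the square identifies their cofibers in weight $k+1$. By Lemma \ref{Hurewicz}, it does so after applying $\TQ$ as well. We get a cofiber sequence
\[
\TQ(\gr\ell_{k+1})_{k+1}\to\TQ(\gr\ell_k)_{k+1}\to\TQ(\gr K)_{k+1}=\Sigma D_{k+1}(u).
\]
The second map is $\gr^{k+1}\rho$, which is an equivalence. So the first term vanishes. Lemma \ref{Hurewicz} now shows that $\LL(u(1))\to\gr\ell_{k+1}$ is an equivalence in weight $k+1$.
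\end{proof}

The $1$-stage $\ell_1=\triv u\fil1$ is split. For $\mu\in\pi_0R_1$, let $\ell_2^\mu$ be the $2$-stage given by the retraction $\rho=(-\mu,1)$ in \eqref{Quadratic}. Note that $\ell_2^0$ is split.

\begin{lemma}\label{Limit}
Let $\ell_1\leftarrow\ell_2^\mu\leftarrow\ell_3\leftarrow\cdots$ be an infinite tower obtained from Proposition \ref{Extend}. Then its limit $\ell$ is a Maurer--Cartan algebra with parameter $\mu$.
\end{lemma}

\begin{proof}
We have $\gr\ell\simeq\LL(u(1))$. So $\TQ(\ell)$ is complete with associated graded $u(1)$, and therefore equals $u\fil1$. The map $\ell\to\ell_1$ lifts to $\ell_2^\mu$, so the parameter $\mu'$ of $\ell$ satisfies $(-\mu,1)\circ(1,\mu')=0$.
\end{proof}

\begin{theorem}\label{MCExists}
Let $R=\Sph_{(p)}[t^{\pm1}]$, and let $\mu\in\Z_{(p)}$ be such that $p$ divides $2\mu$. Then there is a Maurer--Cartan algebra with parameter $\mu$. For odd $p$, it is unique up to equivalence.
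\end{theorem}

\begin{proof}
Start from $\ell_2^\mu$. By Corollary \ref{Groups}(1), the only obstruction which can be non-zero is $o(\ell_{p-1})$, for $p$ odd. In that case $D_k(S^0)_{(p)}=0$ for $2<k<p$, so that $\ell_{p-1}=\ell_2^\mu$.

Change base to $H\F_p[t^{\pm1}]$. Since $p$ divides $\mu$, the stage $\ell_2^\mu$ becomes the split stage $\ell_2^0$. Hence $o(\ell_{p-1})$ has zero image in $H_{-2}(D_p(S^0);\F_p)$, and so is zero by \ref{Groups}(1). The tower therefore continues indefinitely, and Lemma \ref{Limit} provides $\ell$.

Now let $p$ be odd, and let $\ell'$ be another Maurer--Cartan algebra with parameter $\mu$. We lift $\ell'\to\ell_1$ up the tower. Since $\TQ(\ell')=u\fil1$, the obstruction to lifting from $\ell_k$ to $\ell_{k+1}$ lies in $\pi_{-1}D_{k+1}(S^0)_{(p)}$. For $k=1$ it is the difference of the parameters, and for $k\ge2$ the group vanishes by \ref{Groups}(2). The resulting map $\ell'\to\ell$ is the identity on $\gr^1$, hence an equivalence by \eqref{GrFree}.
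\end{proof}

\section{Criterion for integrability}\label{sec:Int}

Fix a base $R$ and a Maurer--Cartan algebra $\ell$ over $R$ with parameter $\mu$. For $\fg\in\Lie(\FF)$, define
\[
\MC(\fg)=\Map_{\Lie(\FF)}(\ell,\fg),
\]
pointed by the zero map. This functor preserves limits. By adjunction,
\begin{equation}\label{MCTriv}
\MC(\triv X)\simeq\Map(u\fil1,X)\simeq\Omega^\infty\abs{F^1X}.
\end{equation}

\begin{proposition}\label{Loops}
There is a natural equivalence of pointed spaces
\[
\Omega\MC(\fg)\simeq\Omega^{\infty+1}\abs{F^1\fg}.
\]
On trivial Lie algebras, it is obtained by looping \eqref{MCTriv}.
\end{proposition}

\begin{proof}
Let $\Sigma\ell$ be the suspension of $\ell$ in $\Lie(\FF)$, so that $\Omega\MC(\fg)=\Map(\Sigma\ell,\fg)$. By \eqref{GrFree}, we have $\gr\Sigma\ell\simeq\LL(\Sigma u(1))$. Thus $\abs{F^1\Sigma\ell}$ is the limit of a tower with layers $D_k(S^1)\ot R_{k-1}$.

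For $k\ge2$ these layers have $\pi_0=0$, by \ref{Layers}(1). So the generator of $\pi_1\abs{\gr^1\Sigma\ell}$ lifts through the tower, and hence to its limit. A choice of lift gives a map
\[
\LL(\Sigma u\fil1)\to\Sigma\ell
\]
which is an equivalence on $\gr$, and therefore an equivalence. Mapping into $\fg$ gives the first claim. The second holds because this map induces the identity of $\Sigma u\fil1$ on $\TQ$.
\end{proof}

To apply $\MC$ to an unfiltered Lie algebra, we use its Whitehead tower. Let $\FF_c\subset\FF$ consist of the objects $X$ with $F^kX$ being $(k+1)$-connective for all $k\ge1$. Let $\CC_{\ge2}\subset\CC$ consist of the $2$-connective objects.

\begin{lemma}\label{Tower}
Both subcategories are closed under $\LL$. The functor $F^1\colon\Lie(\FF_c)\to\Lie(\CC_{\ge2})$ has a right adjoint $W$, with $F^kW\fg=\tau_{\ge k+1}\fg$ for $k\ge1$.
\end{lemma}

\begin{proof}
See Section \ref{sec:Proofs}.
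\end{proof}

\begin{definition}
For $\fg\in\Lie(\CC_{\ge2})$, let $\Exp(\fg)$ be the component of the base point in $\MC(W\fg)$.
\end{definition}

Proposition \ref{Loops} gives a natural equivalence $\Omega\Exp(\fg)\simeq\Omega^{\infty+1}\abs\fg$. In particular $\Exp(\fg)$ is simply connected, and $\pi_n\Exp(\fg)\cong\pi_n\abs\fg$ as groups for $n\ge2$.

\begin{proposition}\label{Product}
The Whitehead product of $x\in\pi_a\Exp(\fg)$ and $y\in\pi_b\Exp(\fg)$ is $\pm2\mu[x,y]$, with a sign depending only on $a$ and $b$.
\end{proposition}

\begin{proof}
We may assume $a,b\ge2$.

\textbf{Step 1: The Whitehead product is a multiple of the bracket.} By the Yoneda lemma, the Whitehead product is given by a universal element of $\pi_{a+b-1}\abs{\LL(\Sigma^au\oplus\Sigma^bu)}$. The free algebra is a sum of terms of arity $(i,j)$ in the two generators. The components of arity $(i,0)$ and $(0,j)$ vanish, since a Whitehead product with $0$ is $0$.

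The term of arity $(i,j)$ is $(i(a-1)+j(b-1)+1)$-connective. So among the remaining terms only the one of arity $(1,1)$ contributes, and it is $\Sigma^{a+b-1}R_1$. Hence the Whitehead product is $c[x,y]$ for an element $c\in\pi_0R_1$ depending only on $a$ and $b$.

\textbf{Step 2: A test object.} For $M,N\in\CC$, the object $\Sigma D_2(M\oplus N)$ has the cross term $M\ot N$ as a summand. By \eqref{Quadratic}, projecting to it defines a split map
\[
\beta\colon\triv(M\oplus N)\fil1\to\triv(M\ot N)\fil2 .
\]
Let $\fh$ be the fiber of $\beta$. It is split, with $\gr^1\fh=M\oplus N$ and $\gr^2\fh=\Sigma^{-1}M\ot N$.

As in the proof of \ref{Extend}, the object $\TQ(\gr\fh)_2$ is the fiber of the projection, namely $\Sigma D_2(M)\oplus\Sigma D_2(N)$. By Lemma \ref{Hurewicz}, it is also the cofiber of the structure map $D_2(M\oplus N)\to\gr^2\fh$. Taking cross effects in $M$ and $N$, we find that the bracket $\Sigma^{-1}M\ot N\to\gr^2\fh$ is an equivalence.

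\textbf{Step 3: The map $\MC(\beta)$.} By \eqref{MCTriv}, this is a map
\[
\Omega^\infty\abs M\times\Omega^\infty\abs N\to\Omega^\infty\abs{M\ot N},
\]
natural in $M$ and $N$. Its source is corepresented by $(u,u)$. So it is the canonical pairing multiplied by an element $\nu\in\pi_0\abs{u\ot u}=\pi_0R_1$.

Evaluating on the pair of identity maps shows that $\nu$ is the composite
\[
u\xrightarrow{\mu}\Sigma D_2(u)\to\Sigma D_2(u\oplus u)\to u\ot u ,
\]
where the middle map is induced by the diagonal. The last two maps compose to the transfer for $\Sigma_2$, which is multiplication by $2$ on $\pi_0$. Hence $\nu=2\mu$.

\textbf{Step 4: Comparison.} Take $M=\Sigma^au$ and $N=\Sigma^bu$. Their generators lift uniquely to classes $x,y$ in $\fh$. Let $z$ be the generator of $\gr^2\fh=\Sigma^{a+b-1}u^{\ot2}$. By Step 2, $[x,y]$ is a unit multiple of $z$. Since $\fh$ is obtained by base change from $R=\Sph$, we have $[x,y]=\pm z$.

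The space $\MC(\fh)$ is the fiber of $\MC(\beta)$. By Step 3, the restriction of $\MC(\beta)$ to $S^a\times S^b$ is the collapse onto $S^{a+b}$ followed by $2\mu$ times the generator. The top cell of $S^a\times S^b$ is attached by the Whitehead product. So the Whitehead product of $x$ and $y$ in $\MC(\fh)$ is, up to sign, the boundary of that class, which is $\pm2\mu z$.

Finally, $\fh$ lies in $\FF_c$. By \ref{Loops}, the unit $\fh\to WF^1\fh$ identifies the base point component of $\MC(\fh)$ with $\Exp(F^1\fh)$, compatibly with the identifications of homotopy groups. Since $\gr^2\fh$ is a summand of $F^1\fh$, we conclude that $c=\pm2\mu$.
\end{proof}

\begin{theorem}[Criterion for integrability]\label{Main}
Let $p$ be a prime and $\lambda\in\Z_{(p)}$. An integration functor with constant $\lambda$ exists if and only if $p$ divides $\lambda$. In that case, it can be chosen to restrict to $\Omega^\infty$ on trivial Lie algebras.
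\end{theorem}

\begin{proof}
($\Leftarrow$) Put $\mu=\lambda/2$, which lies in $\Z_{(p)}$ also for $p=2$. Theorem \ref{MCExists} provides a Maurer--Cartan algebra with parameter $\mu$. By \ref{Loops} and \ref{Product}, the associated functor $\Exp$ is an integration functor with constant $\lambda$. Since $W\triv M=\triv(\tau_{\ge*+1}M)$, the last claim follows from \eqref{MCTriv}.

($\Rightarrow$) This is Corollary \ref{NoUnit} below.
\end{proof}

\begin{corollary}
Let $\fg$ be a simply connected $p$-local spectral Lie algebra. Then $\pi_*\fg$ naturally underlies a realizable $\Pi$-algebra in which the Whitehead product is $\pm p[x,y]$, and in which every suspension $\alpha\in\pi_mS^n$ acts as multiplication by its stable class.
\end{corollary}

\begin{proof}
Take $\pi_*\Exp(\fg)$ for $\lambda=p$. The action of a suspension can be computed in the loop space, which is $\Omega^{\infty+1}\fg$.
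\end{proof}

\begin{example}
Let $Y$ be a simply connected space and $\fg=\LL(\Sigma^\infty Y)_{(p)}$. Then $\pi_*\fg$ is the $E^1$-term of the $p$-local Goodwillie spectral sequence of $Y$. So this $E^1$-term, with $p$ times its bracket, is itself the homotopy of a space.
\end{example}

\begin{remark}
The functor $\MC$ has a left adjoint, which sends a pointed space $Y$ to the tensor $Y\ot\ell$. Since $\TQ$ preserves colimits, this is a complete spectral Lie algebra with Quillen homology $\Sigma^\infty Y_{(p)}$, in analogy with Quillen's Lie model. Unlike in the rational case, $\Exp$ is not an equivalence, since $\Omega\Exp(\fg)$ always has the homotopy type of an infinite loop space.
\end{remark}

\section{Discrete case}\label{sec:Discrete}

In this section, $R$ is either $\Sph_{(p)}[t^{\pm1}]$ or a graded subring of $\Q[t]$. Let $\Lambda=\bigoplus_{w\ge1}\Lambda_w$ be a graded Lie ring in the category of graded $\pi_0R$-modules, and write $\abs\Lambda$ for its part of twist $-1$.

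\begin{lemma}\label{Formal}
The object $(\Sigma^{w+1}H\Lambda_w)_{w\ge1}$ of $\GG$ has a Lie algebra structure, functorial in $\Lambda$, which induces the bracket of $\Lambda$ up to signs depending only on the degrees.
\end{lemma}

\begin{proof}
See Section \ref{sec:Proofs}.
\end{proof}

Summing over the weights gives an object $H\Lambda\in\Lie(\CC_{\ge2})$. For even $n$, let $H\colon\pi_{2n-1}S^n\to\Z$ be the Hopf invariant, with the sign for which the Samelson square has invariant $2$.

\begin{proposition}\label{Operations}
Suppose given a Maurer--Cartan algebra over $R$ with parameter $\mu\ne0$, and let $X=\Exp(H\Lambda)$. Then $\Omega X\simeq\prod_wK(\abs{\Lambda_w},w)$. Moreover, there is a natural isomorphism $\pi_*\Omega X\cong\abs\Lambda$ with the following properties.
\begin{enumerate}
\item The Samelson product is $2\mu[x,y]$.
\item Let $\alpha\in\pi_mS^n$ with $m>n$, and let $x\in\pi_nX$. If $n$ is even and $m=2n-1$, then $\alpha^*x=H(\alpha)\mu[x,x]$. Otherwise $\alpha^*x=0$.
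\end{enumerate}
\end{proposition}

\begin{proof}
The description of $\Omega X$ follows from \ref{Loops}.

(1) By \ref{Product}, the Samelson product in degrees $v,w$ is $\epsilon(v,w)\,2\mu[x,y]$, for signs $\epsilon(v,w)$ independent of $\Lambda$. Take for $\Lambda$ the free graded Lie algebra over $\Q[t^{\pm1}]$ on generators of degrees $v,w,z$. The Jacobi identity is the only relation among the three double brackets of the generators. Since the Samelson product satisfies it too, we get
\[
\epsilon(w,z)\,\epsilon(v,w+z)=\epsilon(v,w)\,\epsilon(v+w,z).
\]
Put $s(1)=1$ and $s(w+1)=s(w)\epsilon(w,1)$. Induction on $w$ gives $s(v+w)=s(v)s(w)\epsilon(v,w)$. So multiplying the identification by $s(w)$ in degree $w$ removes all the signs.

(2) The class $x$ determines a map $\LL(\Sigma^nu)\to H\Lambda$, which preserves weights if the generator is given weight $n-1$. The element $\alpha^*x$ is the image of a universal element of
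\[
\pi_m\abs{\LL(\Sigma^nu)}=\bigoplus_k\pi_m\bigl(D_k(S^n)\ot R_{k-1}\bigr),
\]
which is additive in $\alpha$. The $k$-th summand maps to the part of $H\Lambda$ of weight $k(n-1)$, whose homotopy lies in degree $k(n-1)+1$. This is the bottom degree of $D_k(S^n)$, in which the homotopy is spanned by $k$-fold brackets of the generator.

In a graded Lie ring, the $k$-fold brackets of $x$ vanish for $k\ge3$, and also for $k=2$ if $n$ is odd. The case $k=1$ is excluded by $m>n$. So $\alpha^*x=0$ unless $n$ is even and $m=2n-1$. In that case $\alpha^*x=h(\alpha)[x,x]$ for a homomorphism $h\colon\pi_{2n-1}S^n\to\pi_0R_1$ independent of $\Lambda$. By (1), $h$ sends the Samelson square to $2\mu$. Its source has rank one and its target is torsion-free, so $h=\mu H$.
\end{proof}

\begin{theorem}\label{Scaled}
Let $L$ be any graded Lie ring over $\Z_{(p)}$. There is a simply connected space $X$, functorial in $L$, with $\Omega X\simeq\prod_wK(L_w,w)$, whose homotopy Lie ring is $L$ with the bracket $p[x,y]$. The composition operations are as in \ref{Operations}(2), with $\mu=p/2$ if $p$ is odd and $\mu=1$ if $p=2$.
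\end{theorem}

\begin{proof}
Combine Theorem \ref{MCExists} with Proposition \ref{Operations}.
\end{proof}

\subsection*{Lie rings with nilpotent reductions}

For Lie rings, it is enough that sufficiently long brackets be divisible by $p$. To prove this, we construct a Maurer--Cartan algebra over a ring with prescribed denominators.

Put $r_p=\max(1,p-2)$. Given a family of real numbers $c=(c_p)$ indexed by the primes, with $0\le c_p\le1/r_p$, define
\[
N_m(c)=\prod_pp^{\lfloor c_pm\rfloor},\qquad R(c)=\bigoplus_{m\ge0}\Z\cdot\frac{t^m}{N_m(c)}\subset\Q[t].
\]
The product is finite, and $R(c)$ is a graded subring which grows with $c$. Let $c^{\max}$ be the family $(1/r_p)$.

\begin{proposition}\label{MCInteger}
There is a Maurer--Cartan algebra over $R(c^{\max})$ with parameter $t/2$.
\end{proposition}

\begin{proof}
Start with $c_2=1$ and $c_p=0$ for odd $p$, and with the $2$-stage $\ell_2^{t/2}$ over $R(c)$. Suppose we have reached a $k$-stage over some $R(c)$. Its obstruction lies in
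\[
H_{-2}(D_{k+1}(S^0);\Z)\ot R(c)_k .
\]
If this group is non-zero, it is killed by an odd prime $p$, by \ref{Groups}(3). In that case we increase $c_p$ by $1/k$ and change base. This multiplies $N_k(c)$ by $p$, so the obstruction becomes zero. In either case, Proposition \ref{Extend} provides a $(k+1)$-stage.

By \ref{Groups}(3), the sum of all the increases of $c_p$ is at most
\[
\frac1{p-1}+\sum_{j\ge3}\Bigl(\frac1{p^j-1}+\frac1{2p^j-1}\Bigr)
\le\frac1{p-1}+\frac2{p^2(p-1)}\le\frac1{p-2}.
\]
So every ring used is contained in $R(c^{\max})$. Changing base to this ring gives an infinite tower, and Lemma \ref{Limit} applies.
\end{proof}

Write $\gamma_1L=L$ and $\gamma_{a+1}L=[L,\gamma_aL]$. The ring $L/pL$ is nilpotent of class at most $r$ exactly when $\gamma_{r+1}L\subset pL$.

\begin{theorem}\label{Class}
Let $L$ be a torsion-free graded Lie ring. Assume that for every prime $p$, the ring $L/pL$ is nilpotent of class at most $\max(1,p-2)$. Then $L$ is the homotopy Lie ring of a simply connected space $X$, functorial in $L$, with $\Omega X\simeq\prod_wK(L_w,w)$.

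For even $n$, a class $\alpha\in\pi_{2n-1}S^n$ acts on $\pi_nX$ by $\alpha^*x=\frac12H(\alpha)[x,x]$. All other classes in $\pi_mS^n$ with $m>n$ act by zero.
\end{theorem}

\begin{proof}
Put $R=R(c^{\max})$ and $N_m=N_m(c^{\max})$. The hypothesis gives $\gamma_{a+r_p}L\subset p\gamma_aL$ for all $a\ge1$. Hence $\gamma_{m+1}L\subset p^{\lfloor m/r_p\rfloor}L$ for every $p$, and so $\gamma_{m+1}L\subset N_mL$.

Consider the Lie algebra over $R$
\[
\Lambda=\sum_{a\ge1}R\cdot(\gamma_aL)\,t^{-a}\ \subset\ L\ot\Q[t^{\pm1}].
\]
Its part of twist $-1$ is $\sum_aN_{a-1}^{-1}(\gamma_aL)\,t^{-1}=L\,t^{-1}$. Apply Proposition \ref{Operations} with the Maurer--Cartan algebra of \ref{MCInteger}. Here $2\mu=t$, and $t[xt^{-1},yt^{-1}]=[x,y]t^{-1}$, so the homotopy Lie ring is $L$.
\end{proof}

\begin{example}
If $L$ is rational, then $L/pL=0$ and the hypothesis is vacuous. This recovers Quillen's realization of graded Lie algebras over $\Q$.
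\end{example}

\begin{example}
Let $V$ be a free abelian group graded in positive degrees, and let $V^{[a]}$ be the span of the $a$-fold brackets of elements of $V$ in the free graded Lie algebra on $V\ot\Q$. Then $L=\bigoplus_aN_{a-1}(c^{\max})^{-1}V^{[a]}$ satisfies the hypothesis. If $V$ has finite rank at least $2$, then $L$ is of finite type and is not nilpotent. No prime is inverted in any degree, so $L$ lies outside the scope of tame homotopy theory.
\end{example}

\section{Non-realizable examples}\label{sec:Non}

At the prime $2$, the hypothesis of Theorem \ref{Class} is sharp for a classical reason. The Lie ring with basis $x,[x,x]$, where $x$ has degree $1$, has class $2$. It is not realizable, since the Whitehead square of $S^2$ is divisible by $2$.

The next example works at every prime. Its obstruction is not a relation among primary operations.

Fix $p$ and $m\ge p+1$. Let $N$ be the ideal $(s,s')\subset\Z_{(p)}[s,s']$, modulo the monomials of degree at least $p+2$. Place the monomials of degree $i+1$ in degree $2m+2i$. Let
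\[
L=\Z_{(p)}\{x,x'\}\ltimes N,
\]
where $N$ is abelian, and where $x$ and $x'$ have degree $2$, commute, and act on $N$ as multiplication by $s$ and $s'$. This graded Lie ring is finite and free over $\Z_{(p)}$, and is nilpotent of class $p+1$.

\begin{proposition}\label{Counter}
The graded Lie ring $L$ is not the homotopy Lie ring of any space.
\end{proposition}

\begin{proof}
Suppose it is, and let $G$ be a simplicial group modelling the loop space. Let $F$ be the kernel of the projection to the Postnikov section $G\to K(\Z_{(p)}^2,2)$. Then $F$ is $(2m-1)$-connected, with $\pi_*F=N$. Since $2m+2p\le4m-2$, the map $\pi_iF\to\pi_i^SF$ is an isomorphism for $i\le2m+2p$. All spectra below are localized at $p$.

Conjugation makes $\pi_*^SF$ a module over the Pontryagin ring $\pi_*^S(G_+)$. We have $gfg^{-1}=[g,f]f$, and the multiplication of $F$ agrees with stable addition in the stable range. So in that range, the reduced stable class of an element of $\pi_2G$ acts by the Samelson product.

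Lift the two coordinate maps $\mathbb{C}P^p\to K(\Z_{(p)}^2,2)$ to maps $j,j'\colon\mathbb{C}P^p\to G$. Let
\[
\iota^p\in\pi^S_{2p}\mathbb{C}P^\infty=\pi^S_{2p}\mathbb{C}P^p
\]
be the $p$-th Pontryagin power of the bottom cell. Its Hurewicz image is $p!$ times the top homology class. The map $G\to K(\Z_{(p)}^2,2)$ is multiplicative and is an isomorphism on $\pi^S_{2p}$. Hence $j_*\iota^p=x^p$ and $j'_*\iota^p=(x')^p$.

Let $j$ act on $s'\in\pi_{2m}F$, and let $j'$ act on $s\in\pi_{2m}F$. This gives two stable maps $\Sigma^{2m}\mathbb{C}P^p\to F$. Both restrict to $ss'$ on the bottom cell, so they glue to a stable map
\[
f\colon\Sigma^{2m}P\to F,\qquad P=\mathbb{C}P^p\cup_{S^2}\mathbb{C}P^p .
\]
Let $\delta\in\pi^S_{2p}P$ be the difference of the two copies of $\iota^p$. Then
\[
f_*\delta=s^ps'-s(s')^p ,
\]
which is not divisible by $p$ in $N$.

We claim that $\delta$ is divisible by $p$, which is a contradiction. Let $e\in H_{2p}P$ be the difference of the two top classes, so that $\delta$ has Hurewicz image $p!\,e$. It suffices to show that $e$ is stably spherical and that $\pi^S_{2p}P$ is torsion-free.

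For $p=2$, both statements hold because $P\simeq\mathbb{C}P^2\vee S^4$ and $\pi_4^S\mathbb{C}P^2\cong\Z$. For odd $p$, use the Atiyah--Hirzebruch spectral sequence. The cells of $P$ have even dimensions between $2$ and $2p$. The only non-zero stem between $1$ and $2p-2$ is the odd stem $2p-3$, generated by $\alpha_1$. So $\pi^S_{2p}P$ is torsion-free. The only possible differential on $e$ is given by the dual of $P^1\colon H^2(P;\F_p)\to H^{2p}(P;\F_p)$. This has the same value on the two top classes, so it vanishes on $e$.
\end{proof}

\begin{corollary}\label{NoUnit}
There is no integration functor whose constant $\lambda$ is a unit of $\Z_{(p)}$.
\end{corollary}

\begin{proof}
Apply such a functor to $HL$. The sign argument in \ref{Operations}(1) uses only Definition \ref{Integration}. So the resulting space has homotopy Lie ring $L$ with the bracket $\lambda[x,y]$. Multiplication by $\lambda$ is an isomorphism from this Lie ring to $L$, contradicting Proposition \ref{Counter}.
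\end{proof}

\section{Proofs}\label{sec:Proofs}

\subsection*{The free Lie algebra on a sphere}

Let $\Ste$ be the mod $p$ Steenrod algebra. For odd $p$, let $\Ste(j-1)$ be the subalgebra generated by the Bockstein and the $P^{p^i}$ with $i\le j-2$. We use the following results of Arone and Mahowald \cite[Theorems 3.13, 3.16, 3.17 and \S4.2]{AM}; see also \cite[\S3]{Kjaer}. Let $n$ be odd and positive.

\begin{itemize}
\item[(a)] The group $H^*(D_k(S^n);\F_p)$ vanishes unless $k$ is a power of $p$.
\item[(b)] The Poincar\'e series of $H^*(D_{p^j}(S^n);\F_p)$ is
\[
q^{(n+1)p^j-2j-1}\prod_{i=1}^j\frac{1+q^{2p^{i-1}-1}}{1-q^{2p^i-2}} .
\]
\item[(c)] For odd $p$ and $j\ge1$, this cohomology is free over $\Ste(j-1)$.
\item[(d)] Let $p$ be odd. Then $D_k(S^{n+1})$ is $p$-locally equivalent to $\Sigma D_{p^j}(S^n)$ if $k=p^j$, is $p$-locally equivalent to $D_{p^j}(S^{2n+1})$ if $k=2p^j$, and is $p$-locally zero otherwise.
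\end{itemize}

Statement (b) is a count of their basis of completely unadmissible words. For odd $p$, this basis is indexed by the sequences $(\epsilon_1,s_1,\ldots,\epsilon_j,s_j)$ with $\epsilon_i\in\{0,1\}$, $2s_j>n$, and $s_i>ps_{i+1}-\epsilon_{i+1}$. The degree of such a sequence is $n-j+\sum_i(2(p-1)s_i-\epsilon_i)$. For $p=2$, the conditions are $s_j\ge n$ and $s_i>2s_{i+1}$, and the degree is $n-j+\sum_is_i$.

\begin{proof}[Proof of Proposition \ref{Layers}]
Each $D_k(S^n)$ is the homotopy orbit spectrum of a finite group acting on a finite spectrum. So it is bounded below and of finite type, and its connectivity can be read off from its mod $p$ homology.

(1) By (a) and (b), the lowest class of $D_{p^j}(S^1)$ has degree $2p^j-2j-1$. This is at least $1$ for $j\ge1$.

(2) The Thom isomorphism for the permutation representation of $\Sigma_k$ gives $H^i(D_k(S^0);\F_2)\cong H^{i+k}(D_k(S^1);\F_2)$. This vanishes unless $k=2^j$, and then the lowest class has degree $2^j-2j-1\ge-1$.

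(3) Let $d=2p^N$, with $N$ large compared to $k$. The Thom isomorphism for $d$ copies of the permutation representation gives
\[
H^i(D_k(S^0);\F_p)\cong H^{i+dk}(D_k(S^d);\F_p).
\]
The Thom class is the $p^N$-th power of an integral Thom class. So it is killed by the Bockstein and by $P^i$ for $0<i<p^N$, and the isomorphism commutes with these operations.

Apply (a)--(d) with $n=d-1$. The cohomology of $D_k(S^0)$ vanishes unless $k=p^j$ or $k=2p^j$, and $j\ge1$ since $k\ge3$. In these cases it is free over $\Ste(j-1)$. Its Poincar\'e series is $q^b$ times the product in (b), with $b$ as in the statement.

The bottom class defines a map $D_k(S^0)_{(p)}\to\Sigma^bH\F_p$. Put $e=2(p-1)p^{j-1}$. The algebras $\Ste(j-1)$ and $\Ste$ agree in degrees less than $e$. By freeness, the map is therefore injective on mod $p$ cohomology in degrees less than $b+e$. The product in (b) is a partial product of the Poincar\'e series of $\Ste$, so the map is bijective in that range.

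Its cofiber is thus $(b+e)$-connective, and its fiber is $(b+e-1)$-connective. Since $b\ge-2j-1$ and $e\ge2j+2$, the fiber is connective.
\end{proof}

\subsection*{Whitehead towers and Lie rings}

\begin{proof}[Proof of Lemma \ref{Tower}]
A filtered object with $F^k$ being $(k+1)$-connective for all $k$ is automatically complete. So $\FF_c$ is closed under colimits formed without completion.

Let $X\in\FF_c$. Before completion, $F^k(X^{\ot n})$ is a colimit of objects $F^{a_1}X\ot\cdots\ot F^{a_n}X$ with $\sum a_i\ge k$. It is therefore $(k+n)$-connective. Since $\partial_n$ is $(1-n)$-connective, $D_n(X)$ lies in $\FF_c$. Hence $\LL$ preserves $\FF_c$, and no completion is needed there. Likewise $\LL$ preserves $\CC_{\ge2}$.

Evaluation at $F^0$ is symmetric monoidal and preserves colimits on uncompleted filtered objects. So $F^1=F^0\colon\FF_c\to\CC_{\ge2}$ commutes with the monads $\LL$ and preserves colimits. The induced functor on Lie algebras then has a right adjoint $W$. Since $F^1$ commutes with the free algebra functors, $W$ commutes with the forgetful functors. On underlying objects, the right adjoint of $F^1$ is $M\mapsto(\tau_{\ge k+1}M)_{k\ge1}$.
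\end{proof}

\begin{proof}[Proof of Lemma \ref{Formal}]
Let $\GG_c\subset\GG$ consist of the objects $X$ with $X_w$ being $(w+1)$-connective for all $w$. Let $\GG^\heartsuit\subset\GG_c$ consist of those for which $X_w$ has homotopy only in degree $w+1$. This is an ordinary category. Its inclusion has a left adjoint $\tau$, which records the groups $\pi_{w+1}X_w$.

Since $\partial_k$ is $(1-k)$-connective, $\LL$ preserves $\GG_c$, and
\[
\tau\LL(X)=\bigoplus_k\bigl(\pi_{1-k}\partial_k\ot(\tau X)^{\ot k}\bigr)_{\Sigma_k}.
\]
Here the tensor powers are underived, are taken over $\pi_0R$, and carry the Koszul signs. In particular $\LL$ preserves $\tau$-equivalences. So $\tau\LL$ is a monad on $\GG^\heartsuit$, and its algebras are the Lie algebras in $\GG$ whose underlying object lies in $\GG^\heartsuit$.

The groups $\pi_{1-k}\partial_k=H_*(\partial_k;\Z)$ form the operad for Lie algebras with a bracket of degree $-1$ \cite[Example 9.50]{Ching}. Hence, after shifting degrees by one, a $\tau\LL$-algebra is a graded module with a bracket satisfying graded antisymmetry and the Jacobi identity. In particular $\Lambda$ is one.
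\end{proof}

\end{document}
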